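\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Proj}{\operatorname{Proj}}
\def\p#1{{\mathbb P^{#1}}}

\title[Ulrich sheaves in codimension three]{Ulrich sheaves on arithmetically Gorenstein\\ varieties of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J60; Secondary 13C14, 14M05, 14M12, 17B37}
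\keywords{Ulrich sheaf, Pfaffian variety, determinantal variety, quantum Frobenius.}

\begin{document}

\begin{abstract}
We prove that, in characteristic $0$, every arithmetically Gorenstein variety of codimension $3$ supports an Ulrich sheaf. More generally, the same is true for every variety of the expected codimension defined by a rank condition on a general, symmetric or skew--symmetric homogeneous matrix. There is no restriction on the dimension, on the singularities, on the rank or on the degrees of the entries. The sheaves are built from a complex in positive characteristic, which we lift by means of a quantum group at a root of unity.
\end{abstract}

\maketitle

\section{Introduction and Notation}
In this paper $k$ is an algebraically closed field of characteristic $0$ and $\p N=\Proj k[x_0,\dots,x_N]$. A variety is an integral projective scheme of positive dimension, possibly singular.

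Let $Y\subseteq\p N$ be a closed subscheme of dimension $n\ge1$ with hyperplane class $h$. A non--zero coherent sheaf $\cF$ on $Y$ is {\sl Ulrich} if
$$
H^i\big(Y,\cF(-jh)\big)=0,\qquad i\ge0,\quad j=1,\dots,n.
$$
On a smooth variety such a sheaf is a vector bundle. Its existence implies that a power of the Chow form of $Y$ is the determinant of a matrix which is linear in the Pl\"ucker coordinates. This led D. Eisenbud and F.O. Schreyer to ask in \cite{ESW} whether every variety supports one.

Many surfaces do, e.g. those with $p_g=q=0$ embedded by a non--special line bundle, as shown by G. Casnati in \cite{Cas}. The general answer is negative: C. Anghel found smooth surfaces without Ulrich bundles in \cite{An}, and A.F. Lopez extended the examples to higher dimensions in \cite{Lo}. On the other hand, I. Coskun and H. Nuer recently proved that a Cohen--Macaulay variety has Ulrich bundles once $h$ is replaced by a large multiple (we quote their result from the introduction of \cite{BMM}). Thus the problem is now to decide which varieties support Ulrich sheaves in a {\sl given} embedding.

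The basic positive result valid in all dimensions and degrees is due to J. Herzog, B. Ulrich and J. Backelin \cite{HUB}, and concerns complete intersections. Recall that $Y$ is {\sl arithmetically Gorenstein} if its homogeneous coordinate ring is Gorenstein. In codimension at most $2$ such a $Y$ is a complete intersection, so the first case not covered by \cite{HUB} is codimension $3$. Our main result settles it.

\begin{theorem}\label{tGor}
Every arithmetically Gorenstein variety $Y\subseteq\p N$ of codimension $3$ supports an Ulrich sheaf.
\end{theorem}

By \cite{BE} these varieties are defined by Pfaffians, and our proof applies to the other classical rank conditions as well. Let $\varphi=(f_{ij})$ be a matrix of forms of one of the following three kinds, where a form of negative degree is zero.
\begin{itemize}
\item $\varphi$ has size $s\times t$ and $\deg f_{ij}=a_j-b_i$. Let $D_r(\varphi)\subseteq\p N$ be defined by the minors of order $r+1$, and set $c:=(s-r)(t-r)$.
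\item $\varphi$ is symmetric of order $t$ and $\deg f_{ij}=a-b_i-b_j$. Let $D_r(\varphi)$ be defined by the minors of order $r+1$, and set $c:=\binom{t-r+1}2$.
\item $\varphi$ is skew--symmetric of order $t$, $\deg f_{ij}=a-b_i-b_j$ and $r$ is even. Let $D_r(\varphi)$ be defined by the Pfaffians of order $r+2$, and set $c:=\binom{t-r}2$.
\end{itemize}
Here $a$, $a_j$, $b_i$ are arbitrary integers, and $c$ is the {\sl expected codimension}.

\begin{theorem}\label{tDet}
If $D_r(\varphi)\subseteq\p N$ is a variety of codimension $c$, then it supports an Ulrich sheaf.
\end{theorem}

For matrices of {\sl linear} forms of the first kind this is known: see \cite{BRW}, and also \cite{KMR}, \cite{BT}. In that case one restricts an Ulrich module over the generic determinantal ring. The same substitution with forms of higher degree destroys the linearity of the resolution.

The theorem of \cite{HUB} also implies that the existence of Ulrich sheaves passes to hypersurface sections. We extend this property to degeneracy loci.

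\begin{theorem}\label{tSection}
Let $X\subseteq\p N$ be a closed subscheme supporting an Ulrich sheaf, and assume that all the degrees prescribed for the entries of $\varphi$ are positive.

If the scheme $X\cap D_r(\varphi)$ has dimension $\dim(X)-c\ge1$, then it supports an Ulrich sheaf.
\end{theorem}

We now describe the method and its sources. In characteristic $p$, an iterate of the Frobenius map pushes an Ulrich sheaf for $p^eh$ forward to an Ulrich sheaf for $h$: J. Pine used this for surfaces in \cite{Pi}. The Frobenius map of $Y$ does not lift to characteristic $0$ in general. We lift instead an iterated self--extension of the coordinate ring, as a module over the inverse image of $Y$ under the map raising each coordinate to the power $p^e$. For a hypersurface such a module comes from a generalized Clifford algebra, as in \cite{HUB}. We obtain it from Lusztig's quantum Frobenius \cite{Lu}, together with a product of quantum exponentials of the kind introduced by B. Feigin (see \cite{Be}). When entries of negative degree occur, the rank condition is not adapted to the Borel subgroup singled out by the grading. We deal with this by quantizing its ideal only as a {\sl right} ideal.

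The ranks of our sheaves are very large, and we say nothing about the least possible rank. In particular we do not obtain bundles of rank $2$ as in \cite{Cas}.

In Section \ref{sGeneral} we collect some general results. In Section \ref{sLifting} we prove a lifting criterion. It rests on a version of the theorem of Coskun and Nuer in which the sheaves are presented by matrices of polynomials, and we prove this version in full. In Section \ref{sQuantum} we construct the module required by the criterion. In Section \ref{sProofs} we prove the three theorems above.

\section{General results}\label{sGeneral}
Let $Y\subseteq\p N$ have dimension $n$ and let $\pi\colon Y\to\p n$ be a finite linear projection. By Proposition 2.1 of \cite{ESW}, a non--zero sheaf $\cF$ is Ulrich if and only if $\pi_*\cF$ is trivial. Equivalently, $\cF$ is associated to a graded Cohen--Macaulay module with Hilbert series $m/(1-z)^{n+1}$ for some $m\ge1$. We call such a module Ulrich too.

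\begin{lemma}\label{lCone}
Let $\Phi\colon\cF\to\cG$ be a morphism of coherent sheaves on $Y$ which is not an isomorphism.

If $\Phi$ induces isomorphisms $H^i\big(Y,\cF(-jh)\big)\cong H^i\big(Y,\cG(-jh)\big)$ for all $i$ and $j=1,\dots,n$, then $\ker(\Phi)\oplus\operatorname{coker}(\Phi)$ is Ulrich.
\end{lemma}
\begin{proof}
The cone of $\pi_*\Phi$ is right orthogonal to $\cO_{\p n}(1),\dots,\cO_{\p n}(n)$ in the derived category. By Beilinson's theorem it is a direct sum of shifts of $\cO_{\p n}$. Hence its cohomology sheaves $\pi_*\ker(\Phi)$ and $\pi_*\operatorname{coker}(\Phi)$ are trivial.
\end{proof}

\begin{theorem}\label{tBlowUp}
Let $V$, $V'$ be vector spaces of the same finite dimension over an algebraically closed field $\kappa$. Let $\cS\subseteq\operatorname{Hom}(V,V')$ be a subspace such that $\dim(\cS U)\ge\dim(U)$ for every subspace $U\subseteq V$.

Then $\cS\otimes\Mat_m(\kappa)$ contains an isomorphism $V^{\oplus m}\to V'^{\oplus m}$ for some $m\ge1$.
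\end{theorem}
\begin{proof}
The hypothesis says that the corresponding representation of the Kronecker quiver is semistable. By \cite{Ki} some semi--invariant of positive degree does not vanish on it, and by Theorem 1 of \cite{DW} these semi--invariants are spanned by the determinants in question.
\end{proof}

In the next lemma an {\sl interval} is a non--empty finite set of consecutive integers.

\begin{lemma}\label{lBox}
Let $\gamma>0$. For $i=1,\dots,n$ let $I_i$, $I_i'$, $E_i$ be intervals such that
$$
I'_i=I_i+E_i,\ \ |I'_i|\ge(1+\gamma)|I_i|,\qquad\text{or}\qquad I_i=I'_i-E_i,\ \ |I_i|\ge(1+\gamma)|I'_i|.
$$
Let $B$, $B'$, $E$ be the products of the $I_i$, $I'_i$, $E_i$ respectively. For $S\subseteq B$ set $S':=(S+E)\cap B'$, $\theta:=|S|/|B|$ and $\theta':=|S'|/|B'|$. Then
$$
\theta'\ge\theta+\frac{\gamma}{n(1+\gamma)}\,\theta(1-\theta).
$$
\end{lemma}
\begin{proof}
Let $n=1$. We can assume $S\ne\emptyset$ and $S'\ne B'$. In the first case $|S'|\ge|S|+|E|-1$, hence $|B'\setminus S'|\le|B\setminus S|$ and $1-\theta'\le(1-\theta)/(1+\gamma)$. In the second case $(B'\setminus S')-E\subseteq B\setminus S$, which similarly gives $|S'|\ge|S|$, hence $\theta'\ge(1+\gamma)\theta$. Both inequalities imply the assertion.

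In general $S'$ is obtained from $S$ by operating on one coordinate at a time, in any order, and no such step decreases the density. For a line $L\subseteq B$ parallel to an axis let $\theta_L:=|S\cap L|/|L|$. The Efron--Stein inequality (subadditivity of the variance on a product of probability spaces), applied to the characteristic function of $S$, shows that for some axis the mean of $\theta_L(1-\theta_L)$ is at least $\theta(1-\theta)/n$. It suffices to begin with that coordinate.
\end{proof}

\section{A lifting criterion}\label{sLifting}
Let $\kappa$ be an algebraically closed field of any characteristic. Let $R$ be a Cohen--Macaulay graded domain which is a quotient of $\kappa[t_0,\dots,t_N]$, of dimension $n+1\ge3$ and multiplicity $d$. By the Bertini theorem we can fix a linear system of parameters $y_0,\dots,y_n$ such that $y_2,\dots,y_n$ cut out an integral curve $C\subseteq\Proj R$. The ring $R$ is free over $\kappa[y_0,\dots,y_n]$. We fix a homogeneous basis $b_1=1,b_2,\dots,b_d$, of degrees $\delta_1,\dots,\delta_d\le\delta$.

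Let $Z:=(\p1)^n$, with affine coordinates $z_1,\dots,z_n$. Let $Z\to\p n$ be the finite map for which $y_m$ pulls back to the $m$--th elementary symmetric function of the $z_i$. Its use in this context goes back to \cite{ES}; see also \cite{Pi}. We set $W:=\Proj R\times_{\p n}Z$ and $\one:=(1,\dots,1)$. For $a\in\bZ^n$ the direct image of $\cO_W(a)$ on $Z$ is $\bigoplus_l\cO_Z(a-\delta_l\one)$.

Assume that each $a_i$ is either at least $\delta$ or at most $-2$. Then $\cO_W(a)$ has only one non--zero cohomology group, which we denote by $H(a)$. Its degree is the number of negative $a_i$. Set $J(m):=[0,m]$ for $m\ge0$ and $J(m):=[m+1,-1]$ for $m\le-2$. The \v Cech complex gives the following basis of $H(a)$:
\begin{equation}\label{eqBasis}
z^\nu b_l,\qquad l=1,\dots,d,\quad \nu\in\prod_iJ(a_i-\delta_l).
\end{equation}
We thus regard $H(a)$ as a subspace of the ring
$$
\mathcal R:=R\otimes_{\kappa[y]}\kappa[z_1^{\pm1},\dots,z_n^{\pm1}].
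$$
If $e_i\ge\delta$ and $a_i$, $a_i+e_i$ have the same sign for each $i$, then the product $H(e)\otimes H(a)\to H(a+e)$ is computed by multiplying in $\mathcal R$ and deleting the terms which are not in the basis of $H(a+e)$.

\begin{proposition}\label{pGrowth}
Let $\alpha,\alpha'\in\mathbb R^n$ satisfy $\alpha_i<\alpha_i'$ and $\alpha_i\alpha_i'>0$ for all $i$, and $\alpha_j>0$ for some $j$. Set $a_i:=\lfloor\ell\alpha_i\rfloor$, $a'_i:=\lfloor\ell\alpha'_i\rfloor$ and $e:=a'-a$.

If $\ell$ is large enough, then every subspace $U\subseteq H(a)$ satisfies
$$
\theta':=\frac{\dim(H(e)U)}{\dim H(a')}\ \ge\ \theta:=\frac{\dim(U)}{\dim H(a)}.
$$
\end{proposition}
\begin{proof}
Below, $c_0$ denotes a positive constant provided by Lemma \ref{lBox}. Neither $c_0$ nor the error terms depend on $U$.

We first deal with $\theta$ close to $0$ or to $1$. Order the basis \eqref{eqBasis} by $l$ and then lexicographically by $\nu$. The non--zero elements of $U$ have exactly $\dim(U)$ distinct leading terms. Let $\theta_l$ be the density of those with index $l$ in the box $\prod_iJ(a_i-\delta_l)$. Multiplication by $z^\mu\in H(e)$ sends the leading term to the leading term of the product, provided it is not deleted. Hence Lemma \ref{lBox} with $E_i=[0,e_i]$ gives
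$$
\theta=\sum_lw_l\theta_l,\qquad\theta'\ge\sum_lw'_l\big(\theta_l+c_0\theta_l(1-\theta_l)\big).
$$
Here $w_l$ and $w'_l$ are the relative sizes of the boxes: they are $1/d+O(1/\ell)$, and $\sum w_l=\sum w'_l=1$. Let $\ell$ be large. If $\theta\le1/(3d)$, then all $\theta_l\le1/2$, whence $\theta'\ge\sum w'_l(1+c_0/2)\theta_l\ge\theta$. If $1-\theta\le1/(3d)$, then all $\theta_l\ge1/2$, whence $1-\theta'\le\sum w'_l(1-c_0/2)(1-\theta_l)\le1-\theta$.

For the remaining values of $\theta$ it suffices to prove that
\begin{equation}\label{eqMiddle}
\theta'\ge\theta+c_0\theta(1-\theta)-O(1/\ell).
\end{equation}
We identify $\bigoplus_l\kappa[z_j]b_l$ with the coordinate ring of the affine curve $C\setminus\{y_0=0\}$, and we fix a smooth point $Q$ of this curve. A non--zero $\xi\in\mathcal R$ without negative powers of $z_j$ can be written uniquely as $\sum z^\nu\xi_\nu$, where $z^\nu$ is a monomial in the $z_i$ with $i\ne j$ and $\xi_\nu\in\bigoplus_l\kappa[z_j]b_l$. We set
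$$
\val(\xi):=(\nu,\operatorname{ord}_Q\xi_\nu)\in\bZ^{n-1}\times\bZ,
$$
where $\nu$ is the lexicographically least exponent occurring in $\xi$. Since $C$ is integral, $\val$ is additive on products. Moreover $\val$ takes exactly $\dim(U)$ values on $U\setminus\{0\}$.

If $\xi\in H(a)$, then each $\xi_\nu$ is a section of $\cO_C(a_j)$, so $0\le\operatorname{ord}_Q\xi_\nu\le da_j$. By the Riemann--Roch theorem there is a constant $g$ such that, for large $m$, each integer in $[0,dm-g]$ is the order at $Q$ of a section of $\cO_C(m)$. Thus $\val(H(e)\setminus\{0\})$ contains the box $E$ with sides
$$
E_j:=[0,de_j-g],\qquad E_i:=[0,e_i-\delta]\quad(i\ne j).
$$
We define boxes $B$ and $B'$ as in Lemma \ref{lBox} by
\begin{align*}
I_j&:=[0,da_j],&I'_j&:=I_j+E_j,\\
I_i&:=[0,a_i-\delta],&I'_i&:=I_i+E_i&&\text{if $i\ne j$ and $a_i>0$,}\\
I'_i&:=[a'_i+1,-1],&I_i&:=I'_i-E_i&&\text{if $a_i<0$.}
\end{align*}
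Let $S:=\val(U\setminus\{0\})\cap B$. Up to errors $O(\ell^{n-1})$ we have $|B|=\dim H(a)$, $|B'|=\dim H(a')$ and $|S|=\dim(U)$. For $i\ne j$ the interval $I'_i$ is contained in all the $J(a'_i-\delta_l)$. Therefore, if a product has value in $B'$, the deletion of terms does not change that value. We deduce that $\dim(H(e)U)\ge|(S+E)\cap B'|$, and Inequality \eqref{eqMiddle} follows from Lemma \ref{lBox}.
\end{proof}

\begin{proposition}\label{pComplex}
There is an integer $\ell_0(R)$ with the following property. For each $\ell\ge\ell_0(R)$ there is a morphism
$$
\Phi\colon\bigoplus_{m=1}^n\cO_W(a^m)^{\oplus r_m}\longrightarrow\cO_W(a')^{\oplus r'},\qquad \sum_mr_m\ne r',
$$
whose twist by $\cO_W(-j\ell\one)$ induces isomorphisms in cohomology for $j=1,\dots,n$.
\end{proposition}
\begin{proof}
Let $0<\epsilon<1/3$. For each $i$ we set
$$
a'_i:=\lfloor\ell(i+3\epsilon)\rfloor,\qquad a^m_m:=\lfloor\ell(m+2\epsilon)\rfloor,\qquad a^m_i:=\lfloor\ell(i+\epsilon)\rfloor\quad(i\ne m).
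$$
For large $\ell$ the groups $H_{m,j}:=H(a^m-j\ell\one)$ and $H'_j:=H(a'-j\ell\one)$ are defined, and all have cohomological degree $j-1$. Consider the linear system
\begin{equation}\label{eqSystem}
\sum_{m=1}^n\lambda_m\dim(H_{m,j})=\dim(H'_j),\qquad j=1,\dots,n.
\end{equation}
Divide the $j$--th equation by $d\ell^n\epsilon\,(j-1)!\,(n-j)!$, and let first $\ell\to\infty$ and then $\epsilon\to0$. By \eqref{eqBasis} the system tends to $\lambda_j+\sum_m\lambda_m=3$, which is non--singular and has the solution $\lambda_m=3/(n+1)$. Thus we can fix $\epsilon$ so that, for all large $\ell$, System \eqref{eqSystem} has a solution in positive rational numbers with $\sum\lambda_m>1$. Write $\lambda_m=r_m/r'$ with positive integers $r_m$, $r'$.

Fix $j$. The spaces $V:=\bigoplus_mH_{m,j}^{\oplus r_m}$ and $V':=H_j'^{\,\oplus r'}$ have the same dimension. Let $\cS$ be the space of maps $V\to V'$ induced by all the morphisms $\Phi$. Given $U\subseteq V$, let $U_m\subseteq H_{m,j}$ be the sum of its projections to the $r_m$ copies of $H_{m,j}$. Then
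$$
U\subseteq\bigoplus_mU_m^{\oplus r_m},\qquad \cS U=\Big(\sum_mH(a'-a^m)U_m\Big)^{\oplus r'}.
$$
For large $\ell$, Proposition \ref{pGrowth} yields
$$
\frac{\dim(\cS U)}{\dim(V')}\ge\max_m\frac{\dim(U_m)}{\dim(H_{m,j})}\ge\frac{\dim(U)}{\dim(V)}.
$$
By Theorem \ref{tBlowUp}, after multiplying the $r_m$ and $r'$ by a suitable integer, some $\Phi$ has the required property for this $j$. Taking direct sums, we can use the same integer for all $j$. We obtain $n$ non--empty open subsets of the vector space of morphisms $\Phi$, and we choose $\Phi$ in their intersection.
\end{proof}

The integer $\ell_0(R)$ also works for each ring obtained from $R$ by applying an automorphism of $\kappa$ to the coefficients of its equations.

\begin{theorem}\label{tLifting}
Let $A$ be a local ring with fraction field $k$ and residue field $\kappa$. Let $Y\subseteq\p N$ have dimension $n$ and let $\ell\ge\ell_0(R)$. Assume that there is a non--zero graded $A[t_0,\dots,t_N]$--module $M$ such that:
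\begin{enumerate}
\item each graded piece of $M$ is free of finite rank over $A$;
\item $M\otimes\kappa$ has a finite filtration by graded submodules whose quotients are all isomorphic to $R$;
\item $M\otimes k$ is annihilated by $f(t_0^\ell,\dots,t_N^\ell)$ for each $f$ in the ideal of $Y$.
\end{enumerate}
Then $Y$ supports an Ulrich sheaf.
\end{theorem}
\begin{proof}
Lift the $y_m$ and the $b_l$ to forms in $A[t]$. By (2) the module $M\otimes\kappa$ is free over $\kappa[y]$. By (1) and Nakayama's lemma in each degree, $M$ is free over $A[y]$. Thus it defines a sheaf on $\p n_A$, whose inverse image on $Z_A$ is
$$
\cM\cong\bigoplus_l\cO(-\delta_l\one)^{\oplus\rho},
$$
where $\rho$ is the length of the filtration. Each $t_i$ acts as a map $\cM\to\cM(\one)$.

Let $\Phi$ be as in Proposition \ref{pComplex}. Its entries are combinations of the $b_l$ whose coefficients are sections of line bundles on $Z$. Lifting these coefficients we obtain a morphism
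$$
\Psi\colon\bigoplus_m\cM(a^m)^{\oplus r_m}\longrightarrow\cM(a')^{\oplus r'}
$$
commuting with the $t_i$. The reduction $\Psi\otimes\kappa$ preserves the filtrations given by (2) and induces $\Phi$ on each quotient. By the five lemma its twists by $-j\ell\one$ induce isomorphisms in cohomology for $j=1,\dots,n$. The cohomology of line bundles on $Z_A$ is free over $A$ and commutes with base change. Hence the same assertion holds over $A$, and therefore over $k$.

Let $T:=\Proj\big(k[t]/\operatorname{Ann}(M\otimes k)\big)$, which is finite over $\p n$. The morphism $\Psi\otimes k$ is a morphism of coherent sheaves on $T\times_{\p n}Z$. It is not an isomorphism, because $\sum r_m\ne r'$. By (3), the substitution $x_i=t_i^\ell$ defines a finite map $T\times_{\p n}Z\to T\to Y$, under which $\cO_Y(h)$ pulls back to $\cO(\ell\one)$. We conclude by applying Lemma \ref{lCone} to the direct image of $\Psi\otimes k$.
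\end{proof}

\section{Construction of the module}\label{sQuantum}
It is convenient to treat the three kinds of matrices together. Let $G$ be a split simply connected semisimple group, with a maximal torus $T$, a Borel subgroup $B\supseteq T$, simple roots $\alpha_i$ and root subgroups $u_\beta$. Let $P\supseteq B$ be a parabolic subgroup. We fix the following data.
\begin{itemize}
\item A homomorphism $\chi$ from the root lattice to $\bZ$ which is non--negative on the negative roots.
\item An element $g\in G(k[x_0,\dots,x_N])$ which is a product of elements $u_\beta(f)$, where $\beta$ is a negative root and $f$ is a form of degree $\chi(\beta)$.
\item A point $o\in G/P$ fixed by $T$.
\item A translate $X=uX_w$ of a Schubert variety $X_w=\overline{BwP/P}$ by an element $u$ of the Weyl group. Let $c$ be its codimension.
\end{itemize}
The inverse image of $X$ under the map $\bA^{N+1}\to G/P$, $x\mapsto g(x)o$, is a cone $\widehat Y$. We denote by $Y\subseteq\p N$ the corresponding projective scheme.

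\begin{theorem}\label{tGroup}
If $\widehat Y$ is integral of codimension $c$ and $n:=\dim(Y)\ge1$, then $Y$ supports an Ulrich sheaf.
\end{theorem}

If $n=1$, take a line bundle without cohomology on the normalization of $Y$, push it forward and twist it by $h$. Thus we assume $n\ge2$ in the rest of the section, and we verify the hypotheses of Theorem \ref{tLifting}.

\begin{lemma}\label{lFactor}
We can write $g=\prod_{s=1}^Lu_{-\alpha_{i_s}}(c_sm_s)$, where $c_s\in k$ and $m_s$ is a monomial of degree $\chi(-\alpha_{i_s})$.
\end{lemma}
\begin{proof}
The products allowed for $g$ form a nilpotent group, filtered by the height of the roots. If $\beta$ is a negative root of height at least $2$, then $\beta=\beta'+\beta''$ for negative roots $\beta'$, $\beta''$. Each monomial of degree $\chi(\beta)$ is a product $m'm''$ of monomials of degrees $\chi(\beta')$ and $\chi(\beta'')$. Modulo greater heights, the commutator of $u_{\beta'}(cm')$ and $u_{\beta''}(m'')$ is $u_\beta(Ncm'm'')$ for a non--zero integer $N$. Hence the elements in the statement generate the group modulo its commutator subgroup, and so they generate the group.
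\end{proof}

The $c_s$ lie in a finitely generated subring of $k$. Outside a proper closed subset of its spectrum, the cone defined by the reduction of $g$ is geometrically integral of codimension $c$. We choose such a closed point, of residue characteristic $p\ge5$, and a valuation ring $A$ of $k$ dominating it. The residue field $\kappa$ is algebraically closed.

Let $\ell=p^e$. The ring $A$ contains a primitive $\ell$--th root of unity $\zeta$, which reduces to $1$, and elements $c'_s$ with $c_s'^{\,\ell}=c_s$. Set
$$
g'(t):=\prod_{s=1}^Lu_{-\alpha_{i_s}}\big(c'_sm_s(t)\big)\in G(\kappa[t_0,\dots,t_N]),
$$
and let $R$ be the coordinate ring of the inverse image of $X_\kappa$ under $t\mapsto g'(t)o$. This scheme is obtained from the reduction of $\widehat Y$ by applying the automorphism $a\mapsto a^{1/\ell}$ of $\kappa$. Hence $R$ is a domain of dimension $n+1$. It is Cohen--Macaulay, because Schubert varieties are (see \cite{BK}, Section 3.4) and the codimension is the expected one. Moreover $\ell_0(R)$ can be chosen independently of $e$. {\sl We fix $e$ so that $\ell\ge\ell_0(R)$.}

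\medbreak
We next recall the facts on quantum groups that we need, with the conventions of \cite{Lu}. Let $\mathbf U$ be Lusztig's integral form of the quantum group of $G$, with divided powers $E_i^{(a)}$, $F_i^{(a)}$, specialized to $A$ by $v\mapsto\zeta$. Let $q_i$ be the image of $v_i$. For a dominant weight $\mu$, the Weyl module $V(\mu)$ is free over $A$, and $V(\mu)\otimes\kappa$ is the Weyl module of $G_\kappa$. If $z$ is a weight vector, $|z|_i$ denotes the value of its weight on the coroot $\alpha_i^\vee$.
\begin{enumerate}
\item[(Q1)] On a tensor product we have (\cite{Lu}, 3.1.5)
$$
F_i^{(m)}(z\otimes z')=\sum_{a+b=m}q_i^{\,ab-a|z'|_i}F_i^{(a)}z\otimes F_i^{(b)}z'.
$$
\item[(Q2)] The operator $T_i:=T'_{i,-1}$, given by
$$
T_iz=\sum_{a-b+a'=|z|_i}(-1)^bq_i^{\,aa'-b}F_i^{(a)}E_i^{(b)}F_i^{(a')}z,
$$
is invertible. On a tensor product it has the form $\sum_a\gamma_a\,F_i^{(a)}T_i\otimes E_i^{(a)}T_i$ with $\gamma_a\in A$ (\cite{Lu}, 5.2.1, 5.2.3, 5.3.4). When $q_i=1$ the formula gives the action of a representative of the reflection $s_i$.
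\item[(Q3)] Let $s_{i_1}\cdots s_{i_m}$ be reduced and $\tau:=T_{i_1}\cdots T_{i_m}$. On each weight space, $\tau^{-1}F_{i_1}^{(a)}\tau$ acts as a scalar multiple of an element of the subalgebra $\mathbf U^+$ generated by the $E_i^{(b)}$ (\cite{Lu}, 37.1.3, 41.1.3).
\item[(Q4)] Let $L$ be the simple $G_k$--module of highest weight $\mu$. The quantum Frobenius (\cite{Lu}, 35.1.9) makes it a module $L^{\rm Fr}$ over $\mathbf U\otimes k$, with weights multiplied by $\ell$. The elements $E_i^{(\ell a)}$, $F_i^{(\ell a)}$ act as the classical divided powers of exponent $a$, and the other divided powers act as $0$. By the universal property of Weyl modules there is a surjection $V(\ell\mu)\otimes k\to L^{\rm Fr}$.
\end{enumerate}

Let $\lambda$ be a dominant weight defining an ample line bundle on $G/P$, and set $V_m:=V(m\lambda)$. The natural maps $\iota\colon V_{m+m'}\to V_m\otimes V_{m'}$ make
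$$
\cQ:=\bigoplus_{m\ge0}V_m^\vee
$$
an associative $A$--algebra, graded both by $m$ and by weights. Its reduction $\cQ\otimes\kappa$ is the section ring of $(G/P)_\kappa$.

\begin{proposition}\label{pIdeal}
There is a bigraded right ideal $I\subseteq\cQ$ such that:
\begin{enumerate}
\item the graded pieces of $\cQ/I$ are free over $A$, and $I\otimes\kappa$ is the ideal of $X_\kappa$;
\item if $L$ has highest weight $m\lambda$ and $f\in L^\vee$ vanishes on $X$, then the composite of $f$ with $V_{\ell m}\otimes k\to L^{\rm Fr}$ lies in $I\otimes k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V_{m,w}\subseteq V_m$ be the $\mathbf U^+$--submodule generated by the weight space of the extremal weight $w(m\lambda)$. Its image in $V_m\otimes\kappa$ is the Demazure module, i.e. the span of the cone over $X_w$. Its rank is at most the dimension of the Demazure module over $\mathbb Q(v)$. These two Demazure modules have the same dimension, because the Demazure character formula holds for both (see \cite{Ka} and \cite{BK}, Section 3.3). Hence $V_{m,w}$ is a direct summand of the $A$--module $V_m$.

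Choose a reduced expression $u=s_{i_1}\cdots s_{i_b}$ and set
$$
D_m:=T_{i_1}\cdots T_{i_b}V_{m,w},\qquad I:=\bigoplus_mD_m^\perp.
$$
By (Q2), $D_m$ is a direct summand whose reduction is the span of the cone over $X_\kappa$. This proves (1).

To show that $I$ is a right ideal, we check by induction on $b$ that
\begin{equation}\label{eqCoideal}
\iota(D_{m+m'})\subseteq D_m\otimes V_{m'}.
\end{equation}
For $b=0$ this is clear: $\iota$ maps the extremal vector to a tensor product of extremal vectors, and $V_{m,w}\otimes V_{m',w}$ is stable under $\mathbf U^+$. Let $b\ge1$ and $i:=i_1$. By the inductive hypothesis and (Q2),
$$
\iota(D_{m+m'})\subseteq\sum_aF_i^{(a)}D_m\otimes V_{m'}.
$$
By (Q3) we have $F_i^{(a)}D_m\subseteq D_m$, whence Inclusion \eqref{eqCoideal}.

Finally, by (Q4) the image of $V_{\ell m,w}$ in $L^{\rm Fr}$ lies in the span of the cone over $X_w$. Since $\ell$ is odd, $T_i$ acts on $L^{\rm Fr}$ as a representative of $s_i$. Thus the image of $D_{\ell m}$ lies in the span of the cone over $X$, and (2) follows.
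\end{proof}

We now lift $g'$. Fix $s$ and write $i:=i_s$, $q:=q_i$. Let $\Omega_s:=\operatorname{diag}(1,q,\dots,q^{\ell-1})$, and let $\Sigma_s$ be the cyclic permutation matrix of order $\ell$ such that $\Omega_s\Sigma_s=q\Sigma_s\Omega_s$. We let both act on the $s$--th factor of $(A^\ell)^{\otimes L}$, so that matrices with distinct indices $s$ commute. Set
$$
F:=(A^\ell)^{\otimes L}\otimes A[t_0,\dots,t_N],\qquad \Theta_s:=c'_sm_s(t)\Sigma_s\in\operatorname{End}_{A[t]}(F).
$$
Then $\Omega_s^\ell=1$ and $\Theta_s^\ell=c_sm_s(t^\ell)$. For each of the $\mathbf U$--modules $V$ considered above, define $\Gamma_s\in\operatorname{End}(V)\otimes\operatorname{End}_{A[t]}(F)$ by
$$
\Gamma_s(z):=\sum_{a\ge0}q^{-a(a-1)/2}F_i^{(a)}z\otimes\Omega_s^{|z|_i}\Theta_s^a,
$$
and set $\Gamma:=\Gamma_1\cdots\Gamma_L$. These operators commute with morphisms of $\mathbf U$--modules. We have
$$
\Omega_s^{|z|_i}\Theta_s^a\,\Omega_s^{|z'|_i}\Theta_s^b=q^{-a|z'|_i}\,\Omega_s^{|z|_i+|z'|_i}\Theta_s^{a+b}.
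$$
Comparing with (Q1), we see that $\Gamma_s(z\otimes z')=\Gamma_s(z)\Gamma_s(z')$, where on the right the vectors are tensored and their coefficients are multiplied in $\operatorname{End}_{A[t]}(F)$. The coefficients of distinct $\Gamma_s$ commute, so
\begin{equation}\label{eqMult}
\Gamma(z\otimes z')=\Gamma(z)\Gamma(z').
\end{equation}
Moreover, by (Q4) and because $\ell$ is odd, $\Gamma_s$ acts on $L^{\rm Fr}$ as $u_{-\alpha_i}(c_sm_s(t^\ell))$. Therefore
\begin{equation}\label{eqFrob}
\Gamma=g(t^\ell)\otimes\operatorname{id}_F\qquad\text{on $L^{\rm Fr}$.}
\end{equation}

\medbreak
\noindent{\it Proof of Theorem \ref{tGroup}.}
The point $o$ corresponds to an extremal weight $\mu_0$ of $V_1$. The spaces of weight $m\mu_0$ in $V_m$ and in $V_1^{\otimes m}$ have rank $1$, and $\iota$ identifies them, because it does so over $\kappa$. Thus we can choose generators $\eta_m\in V_m$ with $\iota(\eta_{m+m'})=\eta_m\otimes\eta_{m'}$. By Equality \eqref{eqMult} the formula
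$$
\psi(\xi):=(\xi\otimes\operatorname{id})\big(\Gamma(\eta_m)\big),\qquad\xi\in V_m^\vee,
$$
defines a homomorphism of algebras $\psi\colon\cQ\to\operatorname{End}_{A[t]}(F)$. If $\xi$ is dual to the weight $\mu$, then the entries of $\psi(\xi)$ are forms of degree $\chi(\mu-m\mu_0)$. So $F$ is a left $\cQ$--module and
$$
M:=(\cQ/I)\otimes_\cQ F
$$
is a graded $A[t]$--module. We check the three hypotheses of Theorem \ref{tLifting}.

The ideal of $\widehat Y$ is generated by the polynomials $f(g(x)\eta)$, where $f\in L^\vee$ is as in Proposition \ref{pIdeal} and $\eta\in L$ represents $o$. If $\xi\in I\otimes k$ corresponds to $f$, then Equality \eqref{eqFrob} shows that $\psi(\xi)$ is, up to a non--zero constant, the multiplication by $f(g(t^\ell)\eta)$. Since $\psi(\xi)(F\otimes k)$ maps to zero in $M\otimes k$, hypothesis (3) holds.

Over $\kappa$ the matrices $\Omega_s$ and $\Sigma_s$ all commute, and they are unipotent because their $\ell$--th powers are the identity. Hence they are simultaneously triangular with diagonal entries $1$. This gives a filtration of $F\otimes\kappa$ whose quotients are copies of $\kappa[t]$, generated in degree $0$. On each quotient $\Gamma$ becomes $g'(t)$, so $\cQ\otimes\kappa$ acts through the morphism $t\mapsto g'(t)\eta_1$ from $\bA^{N+1}_\kappa$ to the cone over $(G/P)_\kappa$.

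This morphism avoids the vertex. Away from the vertex the cone is smooth, and the cone over $X_\kappa$ is Cohen--Macaulay of codimension $c$. Its inverse image $\operatorname{Spec}R$ also has codimension $c$. Thus a local free resolution of length $c$ stays exact after pulling back (see \cite{BV}, Theorem 3.5), i.e.
$$
\operatorname{Tor}_i^{\cQ\otimes\kappa}\big((\cQ/I)\otimes\kappa,\kappa[t]\big)=\begin{cases}R&\text{if $i=0$,}\\0&\text{if $i>0$.}\end{cases}
$$
It follows that the higher Tor modules vanish for $F\otimes\kappa$ too, and that $M\otimes\kappa$ is filtered by copies of $R$. This is hypothesis (2).

Finally, take a bigraded resolution of $(\cQ/I)\otimes\kappa$ by finitely generated free modules over the noetherian ring $\cQ\otimes\kappa$. The graded pieces of $\cQ$ and of $\cQ/I$ are free of finite rank over $A$. Hence, by Nakayama's lemma in each degree, it lifts step by step to a resolution $\mathcal L_\bullet$ of $\cQ/I$ by finitely generated free right $\cQ$--modules. Each graded piece of $\mathcal L_\bullet\otimes_\cQ F$ is a complex of free $A$--modules of finite rank. Its reduction is exact in positive homological degrees, by the vanishing just proved. Since $A$ is local, the homology of such a complex in degree $0$ is free. This homology is the corresponding piece of $M$, so hypothesis (1) holds.
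\qed

\section{Pfaffian and determinantal varieties}\label{sProofs}
We can now prove the results stated in the introduction.

\medbreak
\noindent{\it Proof of Theorem \ref{tDet}.}
According to the kind of $\varphi$, let $G$ be $\mathrm{SL}_{s+t}$, $\mathrm{Sp}_{2t}$ or $\mathrm{Spin}_{2t}$. It acts on the Grassmannian, on the Lagrangian Grassmannian, or on a component of the Grassmannian of maximal isotropic subspaces. Let $T$ be the diagonal torus. Taking graphs identifies the space $\mathfrak n$ of matrices of the given kind with an open subset of this homogeneous space. The zero matrix corresponds to a $T$--fixed point $o$, and the open subset is the orbit of $o$ under an abelian unipotent subgroup isomorphic to $\mathfrak n$. The independent entries of a matrix correspond to the roots of $\mathfrak n$.

Let $X$ be the closure of the locus of matrices of rank at most $r$. It is irreducible of codimension $c$ and stable under the stabilizer of $o$. Hence it is a Schubert variety for some Borel subgroup containing $T$. By the second fundamental theorems of invariant theory (see \cite{DP}), the ideal of $X\cap\mathfrak n$ is generated by the minors or the Pfaffians used to define $D_r(\varphi)$.

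The degrees of the entries of $\varphi$ are the values on the roots of $\mathfrak n$ of a homomorphism $\chi$ from the root lattice to $\bZ$. Let $\chi_0$ be the homomorphism with value $1$ on the roots of $\mathfrak n$. We choose $B\supseteq T$ so that each root on which $\chi+\epsilon\chi_0$ is positive, for small $\epsilon>0$, is a negative root. Then $\chi$ is non--negative on the negative roots, and each non--zero entry of $\varphi$ corresponds to a negative root.

Thus the element $g\in G(k[x])$ defined by $\varphi$ is of the form required in Section \ref{sQuantum}. The variety $X$ is a Weyl translate of a Schubert variety for $B$, and $Y=D_r(\varphi)$. The cone $\widehat Y$ is Cohen--Macaulay and integral away from its vertex, hence integral. The statement follows from Theorem \ref{tGroup}.
\qed

\medbreak
\noindent{\it Proof of Theorem \ref{tGor}.}
By the structure theorem of Buchsbaum and Eisenbud \cite{BE}, we have $Y=D_{t-3}(\varphi)$ for a homogeneous skew--symmetric matrix $\varphi$ of odd order $t$. The expected codimension is $\binom32=3$, so Theorem \ref{tDet} applies.
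\qed

\medbreak
\noindent{\it Proof of Theorem \ref{tSection}.}
Let $m$ be the number of independent entries of $\varphi$. Replace each of them, say $f$ of degree $e\ge1$, by $f(x')+u^e+v^e+w^e$. Here $x'$ is a second copy of the variables $x$, and $u,v,w$ are three new variables for each entry. The resulting matrix $\varphi'$ defines a flat morphism $\bA^{N+1+3m}\to\mathfrak n$ with geometrically integral fibres. Hence $D_r(\varphi')$ is a variety of codimension $c$. By Theorem \ref{tDet} it has an Ulrich module $M'$.

Let $M$ be an Ulrich module for $X$. Then $M\otimes_kM'$ is an Ulrich module of dimension
$$
(\dim(X)+1-c)+(N+1+3m).
$$
Its quotient by the $N+1+3m$ linear forms $x_i-x'_i$, $u$, $v$, $w$ is annihilated by the equations of $X\cap D_r(\varphi)$, so it has dimension at most $\dim(X)+1-c$. Therefore these forms are a regular sequence on $M\otimes_kM'$, and the quotient is an Ulrich module for $X\cap D_r(\varphi)$.
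\qed

\begin{example}
Let $S\subseteq\p5$ be a smooth arithmetically Gorenstein surface. By Theorem \ref{tGor} it supports an Ulrich bundle $\cF$. The Jordan--H\"older factors of $\cF$ are Ulrich (see \cite{CH}, Theorem 2.9), so $S$ supports stable Ulrich bundles. By Serre duality $\cE:=\cF\oplus\cF^\vee(3h+K_S)$ is Ulrich too, and $c_1(\cE)=\operatorname{rk}(\cF)(3h+K_S)$. Thus $S$ supports the analogue in higher rank of the special bundles of \cite{Cas}.

E.g., let $S$ be defined by the Pfaffians of order $4$ of a general skew--symmetric $5\times5$ matrix of forms of degree $m$. Then
$$
h^2=5m^3,\qquad K_S=(5m-6)h,\qquad\chi(\cO_S)=\tfrac{69}4m^5+O(m^4),
$$
and the Riemann--Roch theorem gives
$$
\frac{\chi(\cE\otimes\cE^\vee)}{\operatorname{rk}(\cE)^2}=\frac{K_S^2-4\chi(\cO_S)-h^2}4=14m^5+O(m^4).
$$
For large $m$, therefore, these bundles exist although the expected dimension of their moduli space is negative.
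\end{example}

\end{document}
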